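# A short proof of Orlik's torsion conjecture, in dimension five and in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1972 Orlik conjectured a formula, in terms of the weights, for the integral homology of the link of a weighted homogeneous isolated hypersurface singularity. Boyer, Galicki and Simanca proved it for five-dimensional links, using Kollár's computation of the cohomology of Seifert bundles. We give a short proof that uses no Seifert geometry and works in every dimension. For each prime $p$ dividing the degree, we discard the variables whose weights are prime to $p$, divide the remaining weights and the degree by $p$, and follow the effect on two finite groups.

## 1. Introduction

### The statement

Let $\Omega=\{0,\dots,n\}$, and let $w_0,\dots,w_n,d$ be positive integers. Call $f\in\mathbb C[z_0,\dots,z_n]$ *admissible*, with weights $w_i$ and degree $d$, if
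$$f(\lambda^{w_0}z_0,\dots,\lambda^{w_n}z_n)=\lambda^d f(z)\qquad(\lambda\in\mathbb C^*)$$
and $f$ has no critical point outside the origin. The weights need not be coprime. The link of $f$ is the $(n-2)$-connected closed $(2n-1)$-manifold $L=f^{-1}(0)\cap S^{2n+1}$.

Write $d/w_i=u_i/v_i$ in lowest terms. For $I\subseteq\Omega$ put
$$\kappa(I)=\sum_{J\subseteq I}(-1)^{|I|-|J|}\,\frac{\prod_{i\in J}u_i/v_i}{\operatorname{lcm}(u_i:i\in J)},$$
where the empty product and the empty lcm equal $1$. Orlik's algorithm defines numbers $c_I$, for $I\subsetneq\Omega$, recursively by
$$\prod_{J\subseteq I}c_J=\gcd(u_i:i\notin I).\tag{1}$$
It sets $k_I=\kappa(I)$ if $|\Omega\setminus I|$ is odd and $k_I=0$ otherwise, and finally
$$d_j=\prod_{I:\ k_I\ge j}c_I\qquad(j\ge1).$$
Thus $d_j=1$ for $j>\max_I k_I$. (In [BGS, §5] the sum defining $k_I$ is misprinted as a sum over proper subsets. The appendix of that paper uses the full sum, as we do.)

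**Theorem 1 (Orlik's torsion conjecture).** *For every $n\ge2$ and every admissible $f$,*
$$H_{n-1}(L;\mathbb Z)\cong\mathbb Z^{\kappa(\Omega)}\oplus\bigoplus_{j\ge1}\mathbb Z/d_j .$$

The case $n=3$ is the theorem of Boyer, Galicki and Simanca. They state it in the following form.

**Corollary 2.** *Let $n=3$, and put $m_i=c_{\Omega\setminus\{i\}}$ and $2g_i=\kappa(\Omega\setminus\{i\})$. Then*
$$H_2(L;\mathbb Z)\cong\mathbb Z^{\kappa(\Omega)}\oplus\bigoplus_{i:\ m_i>1}(\mathbb Z/m_i)^{2g_i}.$$

### Previous results

The rank is due to Milnor and Orlik [MO], and the torsion formula was conjectured by Orlik [O]. It was known in the following cases:

- three-dimensional links (see [O] and [BGS, §5]);
- Brieskorn–Pham polynomials, by Randell [R];
- five-dimensional links, by an argument of Galicki published in [BGS, Appendix];
- iterated Thom–Sebastiani sums of chain and cycle polynomials, by Hertling and Mase [HM], building on Orlik–Randell [OR] and Cooper [C].

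Hertling and Mase prove, for their class, a stronger conjecture of Orlik on the integral monodromy. We make no claim about that conjecture. Recent applications [IK, JKPW] still treat the torsion formula as a conjecture and use the cases in [HM].

The only earlier proof I know that covers all five-dimensional links is that of [BGS]. Its main ingredient is Kollár's theorem [K] on the cohomology of five-dimensional Seifert bundles, which rests on an integral Leray spectral sequence over a singular surface. The proof then uses quasi-smoothness criteria for weighted curves and surfaces, the Orlik–Wagreich genus formula, and gcd identities that match the result with Orlik's numbers.

### What is new

The proof below needs none of these ingredients. It consists of one lemma on exact sequences, one induction, and a count of prime powers. It does not depend on the dimension, so it also gives Theorem 1 for all $n\ge4$. To my knowledge that case was open.

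The tools are classical. Lemma 3 is a special case of the localization theorem of Smith theory, in Swan's formulation by Tate cohomology ([S]; see also [B, Ch. VII]), and we prove it in full. Restricting $f$ to fixed subspaces is the device used in [M, §9] and [MO] to compute Lefschetz numbers. The new observation is that these tools give a recursion that determines the torsion, provided the even and odd Tate groups are computed together.

## 2. Classical input

Let $F=f^{-1}(1)$ and $\zeta=\exp(2\pi\sqrt{-1}/d)$. The monodromy
$$h(z)=(\zeta^{w_0}z_0,\dots,\zeta^{w_n}z_n)$$
defines an action of the cyclic group $G$ of order $d$ on the smooth manifold $F$. The action need not be faithful. We also write $h$ for the generator of $G$.

We use three published facts. The first two also underlie [BGS].

**(A)** (Milnor [M, §§6, 8, 9].) The reduced homology of $F$ vanishes outside degree $n$, and $\widetilde H_n(F;\mathbb Z)$ is free of finite rank. For $n\ge2$, the group $H_{n-1}(L;\mathbb Z)$ is isomorphic to the cokernel of $h-1$ on $\widetilde H_n(F;\mathbb Z)$.

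**(B)** (Milnor–Orlik [MO].) The kernel of $h-1$ on $\widetilde H_n(F;\mathbb Z)$ has rank $\kappa(\Omega)$.

**(C)** (Illman [I].) A smooth manifold with a smooth action of a finite group has a triangulation on which the group acts simplicially.

After a barycentric subdivision in (C), the stabilizer of each simplex fixes that simplex pointwise. Fixed point sets are then subcomplexes.

The induction also passes through the cases $n=0$ and $n=-1$, where (A) and (B) are immediate. For $n=0$, the set $F$ consists of $d/w_0$ cyclically permuted points, and $\kappa(\Omega)=0$. For $n=-1$ there are no variables, $f=0$ and $F=\emptyset$. In that case $\widetilde H_{-1}(F;\mathbb Z)=\mathbb Z$ with trivial action, and $\kappa(\emptyset)=1$.

## 3. The two Tate groups

Fix a prime $p$, and let $R=\mathbb Z_{(p)}$ be the integers localized at $p$. Put $N=1+h+\dots+h^{d-1}$. For an $R[G]$-module $M$ define
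$$T^0(M)=\ker(h-1)/NM,\qquad T^1(M)=\ker N/(h-1)M,$$
with superscripts read modulo $2$.

Both groups are killed by $d$, because $N$ acts as $d$ on $\ker(h-1)$ and on $M/(h-1)M$. If $M$ is torsion-free, then so is $M/\ker N\cong NM$. In that case
$$T^1(M)=\text{the torsion submodule of }M/(h-1)M.\tag{2}$$

Call $M$ *negligible* if $T^0(M)=T^1(M)=0$. The groups $T^\varepsilon(M)$ are the cohomology of the periodic complex
$$\cdots\to M\xrightarrow{h-1}M\xrightarrow{N}M\to\cdots.$$
So a short exact sequence $0\to M_1\to M_2\to M_3\to0$ gives a long exact sequence, with two consequences.

**(a)** If two of the three modules are negligible, so is the third.

**(b)** If $M_2$ is negligible, then $T^\varepsilon(M_1)\cong T^{\varepsilon+1}(M_3)$.

We also need one computation.

**(c)** If $S\le G$ has order prime to $p$, then the permutation module $M=R[G/S]$ is negligible.

Indeed, $\ker(h-1)$ is spanned by the sum of the basis elements, and $N$ sends each basis element to $|S|$ times this sum. Since $|S|$ is a unit, $T^0(M)=0$. Moreover $\ker N$ consists of the vectors with coefficient sum zero, and these form $(h-1)M$.

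**Lemma 3.** *Let $G$ act simplicially on a finite-dimensional complex $X$, and let $X'$ be an invariant subcomplex, possibly empty. Suppose that the stabilizer of each simplex not in $X'$ fixes it pointwise and has order prime to $p$. Suppose that the reduced $R$-homologies of $X$ and $X'$ are concentrated in degrees $n$ and $n'$, where $n>n'\ge-1$, and call them $H$ and $H'$. Then*
$$T^\varepsilon(H)\cong T^{\varepsilon+n-n'}(H').$$

*Proof.* Let $C_*=C_*(X,X';R)$ be the relative simplicial chain complex, with cycles $Z_*$ and boundaries $B_*$. Each $C_k$ is a direct sum of modules as in (c), so it is negligible.

By the reduced homology sequence of the pair, $C_*$ is exact outside degrees $n'+1$ and $n$. For large $m$ we therefore have exact sequences
$$0\to Z_{n'+1}\to C_{n'+1}\to\dots\to C_0\to0,\qquad 0\to C_m\to\dots\to C_{n+1}\to B_n\to0 .$$
Repeated use of (a) shows that $Z_{n'+1}$ and $B_n$ are negligible.

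If $n=n'+1$, the sequence of the pair reads
$$0\to H\to Z_n/B_n\to H'\to0 .$$
If $n>n'+1$, it gives $H_n(C_*)\cong H$ and $H_{n'+1}(C_*)\cong H'$, and hence an exact sequence
$$0\to H\to C_n/B_n\to C_{n-1}\to\dots\to C_{n'+2}\to Z_{n'+1}\to H'\to0 .$$
In both cases there are $n-n'$ modules between $H$ and $H'$, and all are negligible by (a). Split the sequence into short exact sequences and apply (b) to each. ∎

## 4. The induction

Let $p^e$ be the largest power of $p$ dividing $d$. Put
$$I_s=\{i\in\Omega: p^s\mid w_i\}\qquad(1\le s\le e),$$
so that $I_1\supseteq I_2\supseteq\dots\supseteq I_e$.

**Proposition 4.** *Let $f$ be admissible, with $n\ge-1$, and let $H=\widetilde H_n(F;R)$. For $\varepsilon=0,1$,*
$$T^\varepsilon(H)\cong\bigoplus_{j\ge1}\mathbb Z/p^{a_j^\varepsilon},\qquad a_j^\varepsilon=\#\bigl\{1\le s\le e:\ |\Omega\setminus I_s|\equiv\varepsilon\ (\mathrm{mod}\ 2),\ \ \kappa(I_s)\ge j\bigr\}.$$

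*Proof.* A finite abelian $p$-group is isomorphic to $\bigoplus_{j\ge1}\mathbb Z/p^{b_j}$ for a unique sequence $b_1\ge b_2\ge\dots\ge0$, which we call its *type*. The sequences in the statement are nonincreasing in $j$, so the claim is that they are the types of $T^0(H)$ and $T^1(H)$.

We use induction on $e$. If $e=0$, both groups are killed by the unit $d$, so they vanish. Now let $e\ge1$.

**Step 1: restrict to a fixed subspace.** The element $\sigma=h^{d/p}$ multiplies $z_i$ by $\omega^{w_i}$, where $\omega=\exp(2\pi\sqrt{-1}/p)$. Its fixed space is the coordinate subspace $V=\mathbb C^{I_1}$. Differentiating $f\circ\sigma=f$ at a point $z\in V$ gives
$$\omega^{w_i}\,\partial_if(z)=\partial_if(z).$$
Hence $\partial_if$ vanishes on $V$ for $i\notin I_1$, and every critical point of $f'=f|_V$ is a critical point of $f$.

Thus $f'$ is admissible, with weights $w_i/p$ for $i\in I_1$ and degree $d/p$. Its fibre is $F'=F\cap V$, and its monodromy is the restriction of $h$. The numbers $u_i,v_i$ are unchanged, and the chain of index sets of $f'$ is $I_2\supseteq\dots\supseteq I_e$.

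Put $H'=\widetilde H_{|I_1|-1}(F';R)$. Let $\overline T{}^\varepsilon$ be the Tate groups of $H'$ for the cyclic group of order $d/p$, formed with $N'=1+h+\dots+h^{d/p-1}$. By induction, the $j$-th entry of the type of $\overline T{}^\varepsilon$ is
$$\#\bigl\{2\le s\le e:\ |I_1\setminus I_s|\equiv\varepsilon,\ \ \kappa(I_s)\ge j\bigr\}.\tag{3}$$

**Step 2: pass from order $d/p$ to order $d$.** On $H'$ we have $N=pN'$. Since $H'$ is torsion-free, $\ker N=\ker N'$, and so $T^1(H')=\overline T{}^1$.

Let $\Lambda$ be the kernel of $h-1$ on $H'$. By (A) and (B) it is free of rank $\kappa(I_1)$, and
$$\overline T{}^0=\Lambda/N'H',\qquad T^0(H')=\Lambda/pN'H'.$$
By the Smith normal form, $\Lambda$ has a basis $x_1,\dots,x_{\kappa(I_1)}$ such that $N'H'$ is spanned by vectors $p^{b_j}x_j$ with $b_1\ge b_2\ge\dots\ge0$. Then $pN'H'$ is spanned by the vectors $p^{b_j+1}x_j$. So the type of $T^0(H')$ is obtained from that of $\overline T{}^0$ by adding $1$ to the entries with $j\le\kappa(I_1)$.

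This is exactly the effect of allowing $s=1$ in (3). For both values of $\varepsilon$, the $j$-th entry of the type of $T^\varepsilon(H')$ is therefore
$$\#\bigl\{1\le s\le e:\ |I_1\setminus I_s|\equiv\varepsilon,\ \ \kappa(I_s)\ge j\bigr\}.\tag{4}$$

**Step 3: pass from $F'$ to $F$.** We claim that
$$T^\varepsilon(H)\cong T^{\varepsilon+|\Omega\setminus I_1|}(H').\tag{5}$$
If $I_1=\Omega$, then $F'=F$ and there is nothing to prove. Otherwise, note that $\langle\sigma\rangle$ is the only subgroup of order $p$ in the cyclic group $G$. A point of $F\setminus F'$ is not fixed by $\sigma$, so its stabilizer has order prime to $p$. By (A) and (C), Lemma 3 applies to the pair $(F,F')$ and gives (5).

Since $|\Omega\setminus I_s|=|\Omega\setminus I_1|+|I_1\setminus I_s|$, the proposition follows from (4) and (5). ∎

## 5. Proof of Theorem 1

By (A) and (B), the group $H_{n-1}(L;\mathbb Z)$ has rank $\kappa(\Omega)$. By (A), (2) and Proposition 4, its $p$-primary torsion is $\bigoplus_j\mathbb Z/p^{a_j^1}$. It remains to show that $\nu_p(d_j)=a_j^1$ for every prime $p$, where $\nu_p$ is the $p$-adic valuation.

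Let $s$ range over $\{1,\dots,e\}$. Since $u_i=d/\gcd(d,w_i)$,
$$\nu_p(u_i)=e-\min\bigl(e,\nu_p(w_i)\bigr)=\#\{s: i\notin I_s\}.$$
The sets $\{s:i\notin I_s\}$ are final segments of $\{1,\dots,e\}$. The smallest of several final segments is their intersection, so for $I\subsetneq\Omega$,
$$\nu_p\bigl(\gcd(u_i:i\notin I)\bigr)=\#\{s:I_s\subseteq I\}.$$
Comparing with (1) and using induction on $|I|$, we obtain
$$\nu_p(c_I)=\#\{s:I_s=I\}.\tag{6}$$
In particular the $c_I$ are positive integers. Summing (6) over the sets $I$ with $k_I\ge j$ gives
$$\nu_p(d_j)=\#\bigl\{s:\ |\Omega\setminus I_s|\text{ is odd},\ \ \kappa(I_s)\ge j\bigr\}=a_j^1 .$$
This proves Theorem 1. ∎

## 6. Dimension five

*Proof of Corollary 2.* Let $n=3$. Then $|\Omega\setminus I|$ is odd only for $|I|=1$ or $|I|=3$, and $\kappa(\{i\})=1/v_i-1\le0$. Hence
$$d_j=\prod_{i:\ 2g_i\ge j}m_i .$$
By (6), a prime $p$ divides $m_i$ only if $\Omega\setminus\{i\}$ is one of the sets $I_s$. These sets are nested, so the $m_i$ are pairwise coprime.

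If $m_i>1$, repeating Step 1 shows that $f|_{z_i=0}$ is admissible. So $2g_i$ is a nonnegative integer, by (B). The Chinese remainder theorem now gives
$$\bigoplus_j\mathbb Z/d_j\cong\bigoplus_{i:\ m_i>1}(\mathbb Z/m_i)^{2g_i},$$
and the corollary follows from Theorem 1. ∎

**Remark.** The geometric meaning of $m_i$ and $g_i$ given in [BGS] was not needed above, but it is easy to recover. Assume that $\gcd(w_0,\dots,w_3)=1$ and that the origin is a critical point of $f$.

First, $m_i=\gcd(w_l:l\ne i)$. If $f=z_iq$, then $q(0)=0$ and $f$ is critical along the positive-dimensional set $\{z_i=q=0\}$, which is impossible. So some monomial of $f$ omits $z_i$, and $m=\gcd(w_l:l\ne i)$ divides $d$. As $m$ is prime to $w_i$, we have $I_s=\Omega\setminus\{i\}$ exactly when $p^s\mid m$. Now (6) gives $m_i=m$.

Second, if $m_i>1$, then $g_i$ is the genus of the curve $D_i=\{f=z_i=0\}$ in weighted projective space. By (A) and (B), the three-manifold $L\cap\{z_i=0\}$ has first Betti number $2g_i$. It is a Seifert fibration over $D_i$ with nonzero Euler number, so its first Betti number equals that of $D_i$.

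**Example.** Take the weights $(4,5,12,20)$ and $d=40$. For $p=2$ the chain is $I_1=I_2=\{0,2,3\}$ and $I_3=\emptyset$. Only the first two sets have odd complement, and $\kappa(\{0,2,3\})=2$. For $p=5$ the only set is $I_1=\{1,3\}$, whose complement is even. The torsion is therefore $(\mathbb Z/4)^2$, in agreement with [BGS, §6].

## References

[B] K. S. Brown, *Cohomology of Groups*, Graduate Texts in Math. 87, Springer, 1982.

[BGS] C. P. Boyer, K. Galicki and S. R. Simanca, *The Sasaki cone and extremal Sasakian metrics*, in Riemannian Topology and Geometric Structures on Manifolds, Progr. Math. 271, Birkhäuser, 2009; arXiv:0801.0217.

[C] B. G. Cooper, *On the monodromy at isolated singularities of weighted homogeneous polynomials*, Trans. Amer. Math. Soc. 269 (1982), 149–166.

[HM] C. Hertling and M. Mase, *The integral monodromy of isolated quasihomogeneous singularities*, Algebra Number Theory 16 (2022), 955–1024.

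[I] S. Illman, *Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group*, Math. Ann. 233 (1978), 199–220.

[IK] M. Ishikawa and A. Katanaga, *Topology of the links of cDV singularities of types $cA_n$ for $n>0$ and $cD_n$ for $n>4$*, arXiv:2607.10688.

[JKPW] D. Jeong, I.-K. Kim, J. Park and J. Won, *Sasaki–Einstein metrics on connected sums of $S^3\times S^4$*, arXiv:2608.29695.

[K] J. Kollár, *Einstein metrics on five-dimensional Seifert bundles*, J. Geom. Anal. 15 (2005), 445–476.

[M] J. Milnor, *Singular Points of Complex Hypersurfaces*, Ann. of Math. Studies 61, Princeton University Press, 1968.

[MO] J. Milnor and P. Orlik, *Isolated singularities defined by weighted homogeneous polynomials*, Topology 9 (1970), 385–393.

[O] P. Orlik, *On the homology of weighted homogeneous manifolds*, in Lecture Notes in Math. 298, Springer, 1972, 260–269.

[OR] P. Orlik and R. Randell, *The monodromy of weighted homogeneous singularities*, Invent. Math. 39 (1977), 199–211.

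[R] R. Randell, *The homology of generalized Brieskorn manifolds*, Topology 14 (1975), 347–355.

[S] R. G. Swan, *A new method in fixed point theory*, Bull. Amer. Math. Soc. 65 (1959), 128–130.
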